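# The Bishop and Cheeger–Gromoll theorems in Finsler geometry without S-curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a sharp volume comparison theorem for Finsler manifolds whose only curvature hypothesis is a lower Ricci bound. In particular, if $\mathrm{Ric}\ge n-1$, the Busemann–Hausdorff volume is at most that of the unit sphere, and the round sphere is the only reversible extremal. The underlying two-point inequality characterizes lower Ricci bounds and shows that they are preserved under $C^0$ convergence. We also prove that a closed Finsler manifold of nonnegative Ricci curvature, weighted or not, is finitely covered by the product of a torus and a simply connected manifold.

## 1. Introduction

Throughout, $(M,F)$ is a connected, smooth, strongly convex Finsler manifold without boundary, of dimension $n\ge2$. It need not be reversible. We write $\mathrm{Ric}\ge(n-1)c$ when this holds on all unit vectors. The Busemann–Hausdorff measure is
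$$\mathrm{vol}=\sigma(x)\,dx,\qquad \sigma(x)=\frac{\omega_n}{\mathrm{Leb}\{v:F(x,v)<1\}},$$
where $\omega_n$ is the volume of the Euclidean unit ball. For reversible $F$ it is the Hausdorff measure of the distance $d$.

Let $s_c$ solve $s''+cs=0$, $s(0)=0$, $s'(0)=1$. If $c>0$, set $s_c(r)=0$ for $r\ge\pi/\sqrt c$. The model ball has volume $V_c(r)=n\omega_n\int_0^r s_c^{n-1}$.

### Previous results

Shen [S1] proved that if $\mathrm{Ric}\ge(n-1)c$ and the S-curvature satisfies $|\mathbf S|\le\Lambda$, then forward balls satisfy
$$\mathrm{vol}\,B^+(p,r)\le n\omega_n\int_0^r e^{\Lambda t}s_c(t)^{n-1}dt .$$
Wu and Xin [WX] derived this and other comparison theorems from a Hessian comparison theorem. They applied them to eigenvalues and fundamental groups, again under bounds on $\mathbf S$.

Later volume estimates also involve a non-Riemannian quantity. Ohta [O1] and Cheng–Shen [CS] use weighted Ricci curvatures, which incorporate $\mathbf S$ or its derivative. Wu [W] uses the uniformity constant. Zhao–Shen [ZS] keep the distortion in the comparison integral. See [CF] for a survey. The maximal diameter theorems of Kim–Yim [KY] and Yin–He [YH] assume $\mathbf S=0$ or a weighted bound.

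On the topological side, Ohta [O2] proved that, under nonnegative weighted Ricci curvature, a line splits off one factor $\mathbb R$ diffeomorphically. He noted that it is unclear whether this splitting can be iterated. He obtained the higher-rank splitting and a Betti number estimate for Berwald metrics.

### New results

**Theorem A (sharp volume comparison).** *Let $(M,F)$ be forward complete with $\mathrm{Ric}\ge(n-1)c$. For all nonnegative Borel functions $f_0,f_1$ on $M$ and $k$ on $[0,\infty)$,*
$$\iint k(d(x,y))f_0(x)f_1(y)\,d\mathrm{vol}(x)\,d\mathrm{vol}(y)\le \Big(n\omega_n\int_0^\infty k\,s_c^{n-1}dr\Big)\|f_0\|_{L^2}\|f_1\|_{L^2}.\tag{1}$$
*Moreover:*

1. *Every Borel set $Z$ satisfies $\mathrm{vol}(Z)\le V_c(\operatorname{diam}Z)$.*
2. *If $M$ is closed, the average of $\mathrm{vol}\,B^+(x,r)$ over $x\in M$ is at most $V_c(r)$.*
3. *If $\mathrm{Ric}\ge n-1$, then*
$$\mathrm{vol}(M)\le \frac{\mathrm{vol}(S^n)}{|\pi_1(M)|}.$$
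*In this case $\mathrm{vol}(M)=\mathrm{vol}(S^n)$ if and only if $M$ is simply connected, has flag curvature $K\equiv1$, and has $\mathbf S\equiv0$. For reversible $F$, this happens only for the round unit sphere.*

Thus the vanishing of $\mathbf S$ becomes a conclusion in the equality case. Nonreversible extremals exist: the Zermelo deformations of the round sphere by Killing fields [YH, Proposition 2.5]. For reversible $F$, the Holmes–Thompson volume is at most $\mathrm{vol}$ [D], so it obeys the same sharp bound.

For the next result, let $\Omega\subset M\times M$ be the set of pairs $(x,y)$ with $y\ne x$ and $y$ outside the cut locus of $x$. Let $v_0(x,y)$ and $v_1(x,y)$ be the initial and final velocities of the minimal geodesic $[0,1]\to M$ from $x$ to $y$. Put $\mu=\mathrm{vol}\otimes\mathrm{vol}$ and $j_c(r)=(s_c(r)/r)^{n-1}$. Define measures on $TM$ by
$$\mathcal L=\sigma(x)^2\,dx\,dv,\qquad \mathcal L_c=j_c(F)\,\mathcal L .$$

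**Theorem B (characterization and stability).**

1. *A forward complete Finsler manifold has $\mathrm{Ric}\ge(n-1)c$ if and only if*
$$\mu(E)^2\le \mathcal L_c(v_0(E))\,\mathcal L_c(v_1(E))\quad\text{for every compact }E\subset\Omega.\tag{2}$$
2. *Let $F_i,F$ be Finsler metrics on a closed manifold with $F_i/F\to1$ uniformly. If $\mathrm{Ric}_{F_i}\ge(n-1)c_i$ and $c_i\to c$, then $\mathrm{Ric}_F\ge(n-1)c$.*

For a function $\psi$ on the unit sphere bundle $SM$, primes denote derivatives along the geodesic flow. Consider the condition
$$\mathrm{Ric}+\psi''\ge0\ \text{ on }SM\quad\text{for some }\psi\in C^\infty(SM).\tag{3}$$
Taking $\psi=0$ gives $\mathrm{Ric}\ge0$. Taking $\psi$ to be the distortion of a smooth measure gives Ohta's condition $\mathrm{Ric}_\infty\ge0$, which follows from $\mathrm{Ric}_N\ge0$ for any $N\ge n$.

**Theorem C (structure theorem).** *Let $(M,F)$ be closed and satisfy (3). Put $b=b_1(M)$.*

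1. *$M$ is a smooth fibre bundle over $T^b$, and the bundle becomes trivial over a finite cover of $T^b$.*
2. *A finite cover of $M$ is diffeomorphic to $N\times T^\ell$, with $N$ closed and simply connected. In particular, $\pi_1(M)$ is virtually abelian.*
3. *If $b=n$, or if $M$ is aspherical, then $F$ is locally Minkowskian.*

This extends the Cheeger–Gromoll structure theorem [CG] to all closed Finsler manifolds. To my knowledge, Theorems A and B are new even for reversible metrics, and Theorem C is new for general non-Berwald metrics even in the weighted case.

The relative Bishop–Gromov inequality, by contrast, does need an additional hypothesis.

**Proposition D.** *For $n\ge3$ and any $C$, there is a complete reversible Finsler metric on $\mathbb R\times S^{n-1}$ with $\mathrm{Ric}\ge0$ and a ball satisfying $\mathrm{vol}\,B(p,2R)>C\,\mathrm{vol}\,B(p,R)$.*

The idea behind Theorems A and B is the following. The S-curvature contributes an uncontrolled factor to the Jacobian of the exponential map. That factor is exactly the square root of the Jacobian of the geodesic flow with respect to $\mathcal L$. When both endpoints of the geodesic vary, the Cauchy–Schwarz inequality removes it. The use of Liouville's theorem to average along geodesics goes back to E. Hopf, Green and Berger–Kazdan.

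For Theorem C we avoid iterating a splitting. We construct a parallel form in every nonzero cohomology class, and then differentiate this nonlinear family with respect to the class.

## 2. The two-point Jacobian

We use standard facts about geodesics, Jacobi fields and cut loci from [BCS, S2]. Let $g_v$ be the fundamental tensor. The distortion is the $0$-homogeneous function
$$\tau(v)=\log\frac{\sqrt{\det g_{ij}(x,v)}}{\sigma(x)},$$
and $\mathbf S=\tau'$.

Assume $M$ is forward complete. Let $\varphi$ be the time-one map of the geodesic flow on $TM\setminus0$. It preserves $F$ and is a diffeomorphism onto its image.

The set $\Omega$ is open and has full $\mu$-measure. The set $\mathcal D=v_0(\Omega)$ consists of the vectors $tu$ with $F(u)=1$ and $t$ strictly between $0$ and the cut time of $u$. The map
$$e:\mathcal D\to\Omega,\qquad e(v)=(\pi v,\pi\varphi v),$$
is a diffeomorphism, where $\pi:TM\to M$ is the projection. We have $v_0=e^{-1}$ and $v_1=\varphi\circ v_0$.

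For $v\in\mathcal D\cap T_xM$, let $D(v)>0$ be the absolute determinant of $(d\exp_x)_v$ with respect to the inner products $g_v$ and $g_{\varphi v}$. The first lemma is Bishop's classical computation.

**Lemma 2.1.** *For a unit vector $u$,*
$$D(tu)=1-\tfrac16\mathrm{Ric}(u)t^2+O(t^3).$$
*If $\mathrm{Ric}\ge(n-1)c$, then $D\le j_c(F)$ on $\mathcal D$, with equality everywhere if and only if $K\equiv c$.*

*Proof.* Use a parallel $g_{\dot\gamma}$-orthonormal frame normal to the geodesic $\gamma$ with $\dot\gamma(0)=u$. The Jacobi matrix solves
$$J''+RJ=0,\qquad J(0)=0,\quad J'(0)=I,$$
where $R$ is symmetric with trace $\mathrm{Ric}(\dot\gamma)$. We have $D(tu)=t^{1-n}\det J(t)$. The expansion follows from $J=tI-t^3R(0)/6+O(t^4)$.

The matrix $B=J'J^{-1}$ is symmetric and satisfies $B'+B^2+R=0$. Let $B^\circ$ be its trace-free part. Then $y=(\det J)^{1/(n-1)}$ satisfies
$$y''=-\frac{\mathrm{Ric}+|B^\circ|^2}{n-1}\,y\le -cy,\qquad y(0)=0,\quad y'(0)=1.$$
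Sturm comparison gives $y\le s_c$. If $y\equiv s_c$, then $B=(s_c'/s_c)I$, so $R=cI$. The converse is immediate. ∎

**Lemma 2.2.** *Let $\rho=e^{\tau-\tau\circ\varphi}$. On $\mathcal D$,*
$$e^*\mu=D\rho\,\mathcal L,\qquad \varphi^*\mathcal L=\rho^2\mathcal L,\qquad \varphi^*\mathcal L_c=\rho^2\mathcal L_c.\tag{4}$$

*Proof.* Let $y=\exp_xv$. In coordinates, the definition of $D$ reads
$$\sqrt{\det g_{\varphi v}}\;\Big|\det\frac{\partial y}{\partial v}\Big|=D(v)\sqrt{\det g_v}.$$
Hence $\sigma(y)\,|\det(\partial y/\partial v)|=D(v)\rho(v)\sigma(x)$. This is the first identity.

The Legendre transform $v\mapsto p=g_v(v,\cdot)$ has fibre derivative $g_v$. It conjugates the geodesic flow to the Hamiltonian flow of $\frac12F^{*2}$, which preserves $dx\,dp$. Therefore $\varphi$ preserves
$$\det g_v\,dx\,dv=e^{2\tau}\mathcal L.$$
This is the second identity. The third follows because $F\circ\varphi=F$. ∎

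## 3. Proofs of Theorems A and B

### Proof of Theorem A

By the definition of $\sigma$, the set $\{F<r\}\subset T_xM$ has measure $\omega_nr^n$ with respect to $\sigma(x)dv$. Thus, for every $x$,
$$\int_{T_xM}k(F)\,j_c(F)\,\sigma(x)\,dv=n\omega_n\int_0^\infty k\,s_c^{n-1}dr=:I.$$
By Lemmas 2.1 and 2.2, the left side of (1) is at most
$$\int_{\mathcal D}k(F)\,(f_0\circ\pi)\,(f_1\circ\pi\circ\varphi)\,\rho\,d\mathcal L_c .$$
By Cauchy–Schwarz, the square of this integral is at most
$$\int_{\mathcal D}k(F)(f_0\circ\pi)^2\,d\mathcal L_c\ \cdot\int_{\mathcal D}k(F)(f_1\circ\pi\circ\varphi)^2\rho^2\,d\mathcal L_c .$$
The first factor is at most $I\|f_0\|_2^2$. By (4) and the injectivity of $\varphi$, the second factor equals
$$\int_{\varphi(\mathcal D)}k(F)(f_1\circ\pi)^2\,d\mathcal L_c\le I\|f_1\|_2^2.$$
This proves (1).

For assertion 1 we may assume that $\operatorname{diam}Z=\sup_{Z\times Z}d$ is finite. Then $Z$ is relatively compact and has finite volume. Take $f_0=f_1=1_Z$ and $k=1_{[0,\operatorname{diam}Z]}$. For assertion 2, take $f_0=f_1=1$ and $k=1_{[0,r)}$.

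Now let $c=1$. By the Finsler Bonnet–Myers theorem, the universal cover is compact and has diameter at most $\pi$. Applying assertion 1 to it gives the inequality in assertion 3.

Suppose $\mathrm{vol}(M)=\mathrm{vol}(S^n)$. Then $M$ is simply connected, and equality holds throughout
$$\mathrm{vol}(M)^2=\int_{\mathcal D}D\rho\,d\mathcal L\le\int_{\mathcal D}\rho\,d\mathcal L_1\le\sqrt{\mathcal L_1(\mathcal D)\,\mathcal L_1(\varphi\mathcal D)}\le\mathrm{vol}(M)\,\mathrm{vol}(S^n).\tag{5}$$
Equality in the first inequality gives $K\equiv1$, by Lemma 2.1. Equality in the second makes the continuous function $\rho$ constant on $\mathcal D$. Since $\rho(tu)\to1$ as $t\to0$, the constant is $1$. Hence $\tau$ is constant along geodesics, that is, $\mathbf S\equiv0$.

Kim and Yim [KY] proved that a closed reversible Finsler manifold with $K\equiv1$ and $\mathbf S\equiv0$ is Riemannian. So in the reversible case $M$ is the round sphere.

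Conversely, let $M$ be simply connected with $K\equiv1$ and $\mathbf S\equiv0$. We recall why all cut times equal $\pi$. Since $J(t)=\sin t\cdot I$, the map $\exp_x$ is nonsingular on $\{F<\pi\}$ and sends $\{F=\pi\}$ to a single point $x^*$. The final-velocity map $S_xM\to S_{x^*}M$ is continuous and injective, hence a homeomorphism. So $\exp_x$ induces a local homeomorphism from the sphere $\{F\le\pi\}/\{F=\pi\}$ to $M$. This is a covering, hence a bijection. As $\operatorname{diam}M\le\pi$, every geodesic minimizes up to time $\pi$.

Thus $\mathcal D=\{0<F<\pi\}$, $D=j_1(F)$ and $\rho=1$. Equality therefore holds throughout (5). ∎

**Corollary 3.1.** *Let $(M,F)$ be complete, noncompact and reversible, with $\mathrm{Ric}\ge-(n-1)\kappa^2$ for some $\kappa\ge0$. Then*
$$\mathrm{vol}\,B(p,r)\le V_{-\kappa^2}(2r),\qquad \lambda_1(M)\le(n-1)^2\kappa^2 .$$
*Here $\lambda_1$ is the infimum of $\int F^*(du)^2\,d\mathrm{vol}\big/\int u^2\,d\mathrm{vol}$ over nonzero compactly supported Lipschitz functions. In particular, $\mathrm{Ric}\ge0$ implies $\mathrm{vol}\,B(p,r)\le2^n\omega_nr^n$ and $\lambda_1(M)=0$.*

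*Proof.* The ball has diameter at most $2r$, which gives the first bound. Hence $u=e^{-\beta d(p,\cdot)}$ lies in $L^2$ for $\beta>(n-1)\kappa$. It satisfies $F^*(du)=\beta u$ almost everywhere. Test with $(u-\varepsilon)_+$ and let $\varepsilon\to0$. ∎

We do not claim that the constants in this corollary are optimal.

### Proof of Theorem B

**Part 1.** If $\mathrm{Ric}\ge(n-1)c$, then $\mu(E)\le\int_{v_0(E)}\rho\,d\mathcal L_c$. Cauchy–Schwarz and (4) give (2).

Conversely, apply (2) to the images under $e$ of small closed coordinate balls shrinking to $v\in\mathcal D$. By (4), in the limit
$$D(v)^2\rho(v)^2\le j_c(F(v))^2\rho(v)^2.$$
So $D\le j_c(F)$. Comparing the expansion in Lemma 2.1 with $j_c(t)=1-\frac16(n-1)ct^2+O(t^4)$ gives $\mathrm{Ric}\ge(n-1)c$.

**Part 2.** An index $i$ marks the objects associated with $F_i$. The distances $d_i$ are uniformly Lipschitz and converge uniformly to $d$. The densities of $\mu_i$ and $\mathcal L^i_{c_i}$ converge locally uniformly to those of $\mu$ and $\mathcal L_c$. Almost every point of $\Omega$ lies in every $\Omega_i$.

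We claim that, along a subsequence, $v_0^i\to v_0$ and $v_1^i\to v_1$ almost everywhere. Put $Y=v_1/d$ and $Y_i=v_1^i/d_i$. Let $p_i$ be the differential of $d_i(x,y)$ in $y$. The first variation formula gives
$$F_i^*(p_i)=F_i(Y_i)=p_i(Y_i)=1.$$
The field $Y$ is smooth on $\Omega$, and the derivative of $d$ along it is $1$. Hence $p_i(Y)\to1$ in distributions on $\Omega$. Also $p_i(Y)\le F_i(Y)\le1+o(1)$ uniformly. Together these imply $p_i(Y)\to1$ in $L^1_{\rm loc}(\Omega)$, and so almost everywhere along a subsequence.

At a point of convergence, any limit point $(p_\infty,Y_\infty)$ of $(p_i,Y_i)$ satisfies
$$F^*(p_\infty)=F(Y_\infty)=F(Y)=p_\infty(Y_\infty)=p_\infty(Y)=1 .$$
Strict convexity of the unit ball of $F$ forces $Y_\infty=Y$. Thus $v_1^i\to v_1$. The same argument, with minus the differential in $x$, applies to $v_0$. This proves the claim.

Let $E\subset\Omega$ be compact. Let $O_0\supset v_0(E)$ and $O_1\supset v_1(E)$ be open and relatively compact in $TM$. Set
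$$E_i=\{z\in E\cap\Omega_i:\ v_0^i(z)\in O_0,\ v_1^i(z)\in O_1\}.$$
By the claim, $\mu_i(E_i)\to\mu(E)$. By Part 1 and inner regularity,
$$\mu_i(E_i)^2\le\mathcal L^i_{c_i}(O_0)\,\mathcal L^i_{c_i}(O_1).$$
Let $i\to\infty$, and then shrink $O_0$ and $O_1$. This gives (2) for $F$, and Part 1 finishes the proof. ∎

## 4. Parallel forms

In this section and the next, $M$ is closed and satisfies (3). We lift $F$ and $\psi$ to the universal cover $\widetilde M$, and extend $\psi$ to be $0$-homogeneous.

Where $du\neq0$, let $\nabla u$ be the inverse Legendre transform of $du$. The Hessian of Wu and Xin [WX] is
$$H(u)_{ij}=\partial_i\partial_ju-\Gamma^k_{ij}(x,\nabla u)\,\partial_ku,$$
where $\Gamma$ is the Chern connection. Define
$$Q(u)=g^{ij}(\nabla u)H(u)_{ij}-\psi'(\nabla u)=A^{ij}(x,du)\,\partial_i\partial_ju+A^0(x,du).$$
The coefficients are smooth for $du\ne0$, and $(A^{ij})$ is positive definite. The operator $Q$ is positively $1$-homogeneous and depends only on $du$. We therefore also write $Q(\omega)$ for a nowhere vanishing closed $1$-form $\omega$.

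Suppose $u$ is smooth and $F^*(du)\equiv1$. Then $V=\nabla u$ is a geodesic field, and $H(u)$ is the Hessian of $u$ for the Riemannian metric $g_V$ [O2, Lemma 2.3]. As an endomorphism, it annihilates $V$ and satisfies the Riccati equation along $V$ (compare [WX, §5]):
$$H'+H^2+R_V=0.\tag{6}$$
Here $R_V$ is the flag curvature operator.

Apply this to $r=d(p,\cdot)$ on $\widetilde M$, along a minimal geodesic before its cut point. By (3) and (6), the function $m=\operatorname{tr}H(r)=(\log\det J)'$ satisfies
$$(t^2m)'\le 2tm-\frac{t^2m^2}{n-1}+t^2\psi''\le n-1+t^2\psi''.$$
Integrating, and then integrating by parts twice as in [FLZ], gives
$$Q(r)=m-\psi'\le \frac{C_0}{r},\qquad C_0=n-1+4\|\psi\|_\infty.\tag{7}$$

Call $U:\widetilde M\to\mathbb R$ *dominated* if $U(y)-U(x)\le d(x,y)$ for all $x,y$. A dominated $U$ is a *backward solution* if every $x$ admits a unit speed geodesic $\gamma:(-\infty,0]\to\widetilde M$ with $\gamma(0)=x$ and $U(\gamma(t))=U(x)+t$. A *forward solution* is defined in the same way using $[0,\infty)$. These are weak KAM solutions in the sense of Fathi [F].

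The next proof uses the barrier method for quasilinear operators, as in [E, AGH].

**Lemma 4.1.** *Let $U^-$ be a backward solution and $U^+$ a forward solution. If $U^--U^+$ attains its minimum, then it is constant. Moreover, $U=U^-$ is smooth and satisfies*
$$F^*(dU)=1,\qquad Q(U)=0,\qquad H(U)=0,\qquad R_{\nabla U}=0.$$

*Proof.* **Barriers.** Let $\gamma$ be a backward ray for $U^-$ ending at $x$. It is minimizing, by domination. For $s>0$ put
$$f^-_s=U^-(x)-s+d(\gamma(-s),\cdot).$$
Then $f_s^-\ge U^-$, with equality at $x$. Since $\gamma$ minimizes on $[-s-1,0]$, the segment $\gamma|_{[-s,0]}$ is the unique minimizer between its endpoints, and they are not conjugate. So $f_s^-$ is smooth near $x$.

Fix $s_0>0$ smaller than the injectivity radius. For $s\ge s_0$, the triangle inequality gives $f^-_s\le f^-_{s_0}$, with equality at $x$. Combining this with (7), we have at $x$
$$F^*(df_s^-)=1,\qquad \partial^2f_s^-\le C_1I,\qquad Q(f_s^-)\le C_0/s.\tag{8}$$
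Here $\partial^2$ is the coordinate Hessian. The constant $C_1$ is uniform for $s\ge s_0$ and for $x$ in a compact part of a chart.

Apply the same argument to $-U^+$, with the reverse metric $F(-v)$ and the weight $\psi(-v)$. We obtain functions $f_s^+\le U^+$, smooth near $x$ and equal to $U^+$ at $x$, such that at $x$
$$F^*(df_s^+)=1,\qquad \partial^2f_s^+\ge -C_1I,\qquad Q(f_s^+)\ge -C_0/s.\tag{9}$$

**The difference is constant.** Normalize so that $w=U^--U^+$ has minimum $0$, and suppose $w\not\equiv0$. In a suitable chart there is a closed ball $\{|x|\le R\}$ on which $w$ vanishes at exactly one point $x_0$, and $|x_0|=R$. Let $W$ be a small closed ball around $x_0$ that does not contain the origin. Put
$$\chi=e^{-\lambda|x|^2}-e^{-\lambda R^2},$$
where $\lambda>0$ will be fixed below.

Given $\lambda$, choose $\delta>0$ so small that $w-\delta\chi>0$ on $\partial W$ and $\|\delta\,\partial^2\chi\|\le1$ on $W$. Since $w-\delta\chi$ vanishes at $x_0$, its minimum over $W$ is attained at an interior point $z$. Take the barriers $f^\pm=f_s^\pm$ at $z$. Then $f^--f^+-\delta\chi$ has a local minimum at $z$, so at $z$
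$$df^--df^+=\delta\,d\chi,\qquad \partial^2f^--\partial^2f^+\ge\delta\,\partial^2\chi .$$
With (8) and (9), this gives $\|\partial^2f^+\|\le C_1+1$.

The coefficients of $Q$ are Lipschitz on the unit cosphere bundle over $W$. Consequently, at $z$,
$$\frac{2C_0}{s}\ge Q(f^-)-Q(f^+)\ge\delta\Big(A^{ij}(z,df^-)\,\partial_i\partial_j\chi-C_2|d\chi|\Big),$$
where $C_2$ is independent of $\lambda$, $\delta$ and $s$. The bracket equals
$$e^{-\lambda|z|^2}\big(4\lambda^2A^{ij}z_iz_j-2\lambda\operatorname{tr}A-2C_2\lambda|z|\big).$$
The matrices $(A^{ij})$ are uniformly elliptic on this cosphere bundle, and $|z|$ is bounded away from $0$ on $W$. So we can fix $\lambda$ at the outset such that the bracket has a positive lower bound. Letting $s\to\infty$ gives a contradiction.

**Regularity.** Now $U=U^-=U^+$ has barriers on both sides at every point. It is therefore locally semiconcave and semiconvex, hence $C^{1,1}_{\rm loc}$, and $F^*(dU)=1$.

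At a point of twice differentiability, $dU=df_s^\pm$ and $\partial^2f_s^+\le\partial^2U\le\partial^2f_s^-$. Letting $s\to\infty$ gives $Q(U)=0$ almost everywhere. View this as a linear elliptic equation with Lipschitz coefficients and right side. Elliptic regularity [GT, Theorem 9.19] and bootstrapping show that $U$ is smooth.

With $V=\nabla U$, the trace of (6) gives
$$0=V(Q(U))=-|H(U)|^2-\mathrm{Ric}(V)-\psi''(V).$$
By (3), $H(U)=0$. Then (6) gives $R_V=0$. ∎

**Proposition 4.2.** *Every nonzero class $a\in H^1(M;\mathbb R)$ contains a unique smooth closed form $\omega_a$ with $F^*(\omega_a)$ constant. Its inverse Legendre transform $V_a$ is parallel for $g_{V_a}$ and satisfies $R_{V_a}=0$. The map $(a,x)\mapsto\omega_a(x)$ is smooth and positively homogeneous in $a$.*

*Proof.* **Existence.** Let $\eta$ be a smooth representative of $a$. After scaling $a$, assume that
$$\sup_\gamma\frac{\int_\gamma\eta}{L(\gamma)}=1,$$
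where $\gamma$ ranges over nonconstant closed curves and $L$ is length. Let $h$ be a primitive of $\eta$ on $\widetilde M$. Closing up projected paths by paths of bounded length shows that
$$h(y)-h(x)\le d(x,y)+C.\tag{10}$$

For $T>0$, let $\nu(T)=\max\{h(y)-h(x):d(x,y)\le T\}$. The maximum exists by cocompactness. Cutting the $j$-th iterate of a closed curve into pieces of length at most $T$ gives
$$j\int_\gamma\eta\le\Big(\frac{jL(\gamma)}T+1\Big)\nu(T).$$
Letting $j\to\infty$ and taking the supremum over $\gamma$, we get $\nu(T)\ge T$.

Define
$$U^-(x)=\liminf_{h(y)\to-\infty}\big(h(y)+d(y,x)\big),\qquad U^+(x)=\limsup_{h(y)\to+\infty}\big(h(y)-d(x,y)\big).$$
By (10), $U^-\ge h-C$. Since $\nu(T)\ge T$, there are points $y_T,z_T$ with
$$d(y_T,z_T)\le T\le h(z_T)-h(y_T).$$
Using deck transformations, we may keep $z_T$ in a fixed compact set. Then $h(y_T)\to-\infty$, while $h(y_T)+d(y_T,x)\le h(z_T)+d(z_T,x)$ stays bounded above. So $U^-$ is finite. It is dominated, and $U^--h$ is invariant under deck transformations.

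Choose $y_j$ realizing the lower limit at $x$. Then $d(y_j,x)\to\infty$, and minimal geodesics from $y_j$ to $x$ subconverge to a backward ray $\gamma$. Testing the definition of $U^-(\gamma(-s))$ with the same sequence gives $U^-(\gamma(-s))\le U^-(x)-s$. Domination gives equality. Thus $U^-$ is a backward solution. Symmetrically, $U^+$ is a forward solution and $U^+-h$ is invariant.

The function $U^--U^+$ descends to $M$, so it attains its minimum. By Lemma 4.1, $\omega_a=dU^-$ is a smooth representative of $a$ of constant norm, $V_a$ is parallel, and $R_{V_a}=0$. Also $Q(\omega_a)=0$.

**Uniqueness.** Two cohomologous closed forms agree at a critical point of a primitive of their difference. If both have constant norm, the norms are therefore equal, and we may scale them to $1$. Their primitives on $\widetilde M$ are both forward and backward solutions, as one sees by following the gradient lines. Lemma 4.1 shows that the forms coincide. Homogeneity in $a$ follows.

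**Smooth dependence.** Fix $a_0\ne0$. Choose smooth representatives $\eta_a$, linear in $a$, with $\eta_{a_0}=\omega_{a_0}$. For an integer $l\ge0$, consider the equation
$$Q(\eta_a+du)-t=0,\qquad (u,t)\in \big(C^{l+2,1/2}(M)/\mathbb R\big)\times\mathbb R,$$
near $(a,u,t)=(a_0,0,0)$.

Its linearization in $(u,t)$ is $\mathcal Pu-t$, where $\mathcal P$ is a scalar second order elliptic operator with no zeroth order term. The operator $\mathcal P$ has index zero. By the maximum principle, its kernel consists of the constants and its range does not contain $1$. So the linearization is an isomorphism onto $C^{l,1/2}(M)$. The implicit function theorem gives solutions $(u_a,t_a)$ depending smoothly on $a$.

Write $\omega_a-(\eta_a+du_a)=dw$. At a maximum and at a minimum of $w$ the two forms agree. Ellipticity and $Q(\omega_a)=0$ give $t_a\ge0$ at the former and $t_a\le0$ at the latter. So $t_a=0$.

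Subtracting the two equations now gives $|A^{ij}(x,\omega_a)\partial_i\partial_jw|\le C|dw|$ locally. By Hopf's strong maximum principle, $w$ is constant. Hence $\omega_a=\eta_a+du_a$. Since $a_0$ and $l$ were arbitrary, the family is smooth. ∎

## 5. Proof of Theorem C

### The fibration

Assertion 1 is trivial for $b=0$, so let $b\ge1$. The function $\mathcal E(a)=\frac12F^*(\omega_a)^2$ is smooth, positive and $2$-homogeneous on $H^1(M;\mathbb R)\setminus0$.

Fix $a\ne0$, and write $V=V_a$ and $g=g_V$. For $\xi\in H^1(M;\mathbb R)$ put
$$\theta_\xi=\frac{d}{dt}\Big|_{t=0}\omega_{a+t\xi}.$$
This is a closed form in the class $\xi$, and it depends linearly on $\xi$. The second derivative of $\omega_{a+t\xi}$ at $t=0$ is closed with zero cohomology class, so it equals $dq$ for a smooth function $q$ on $M$.

Differentiating $\frac12F^*(\omega_{a+t\xi})^2=\mathcal E(a+t\xi)$ once and twice gives
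$$\theta_\xi(V)=d\mathcal E_a(\xi),\qquad |\theta_\xi|_g^2+V(q)=d^2\mathcal E_a(\xi,\xi).\tag{11}$$
Both right sides are constant on $M$. By the first identity and Cartan's formula, the flow of $V$ preserves $\theta_\xi$. It also preserves $g$, since $V$ is parallel. By the second identity, $V(q)$ is then constant along each orbit. As $q$ is bounded, $V(q)=0$.

It follows that $|\theta_\xi|_g$ is constant on $M$. In particular, $\theta_\xi$ vanishes nowhere when $\xi\ne0$.

Let $\xi_1,\dots,\xi_b$ be a basis of $H^1(M;\mathbb Z)$, and fix $x_0\in M$. The map
$$P_a:M\to\mathbb R^b/\mathbb Z^b,\qquad P_a(x)=\Big(\int_{x_0}^x\theta_{\xi_1},\dots,\int_{x_0}^x\theta_{\xi_b}\Big),$$
is therefore a submersion. By Ehresmann's theorem it is a fibre bundle. It is surjective on fundamental groups, so its fibres are connected.

### Triviality over a finite cover

By (11), $dP_a(V_a)$ is the constant vector $(d\mathcal E_a(\xi_j))_j$. For each $i$, choose $a_i$ maximizing the $i$-th coordinate on the compact hypersurface $\{\mathcal E=1\}$. Then $dP_{a_i}(V_{a_i})$ is a nonzero multiple of the $i$-th standard basis vector $e_i$.

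The closure of the flow of $V_{a_i}$ in the compact Lie group $\mathrm{Isom}(M,g_{V_{a_i}})$ is a torus. Each of its elements covers a translation of $T^b$ in the $i$-th coordinate. This defines a nontrivial character of the torus, which is nontrivial on some circle subgroup. We obtain a smooth flow $\Phi^i_t$, periodic with an integer period, such that
$$P_{a_i}\circ\Phi^i_t=P_{a_i}+te_i.$$

If $b\ge2$, any two nonzero classes are joined by a smooth path $a(s)$ of nonzero classes. The map $(x,s)\mapsto(P_{a(s)}(x),s)$ is a proper submersion. Lifting $\partial_s$ and integrating shows that the bundles $P_{a(s)}$ are isomorphic over the identity of $T^b$. After conjugating the flows, we may therefore assume that
$$P\circ\Phi_t^i=P+te_i\qquad(i=1,\dots,b)$$
for the single bundle $P=P_{a_1}$. For $b=1$ this already holds.

Let $m$ be a common integer period, and let $N=P^{-1}(0)$. Define
$$\Psi:N\times(\mathbb R/m\mathbb Z)^b\to M,\qquad \Psi(z,t)=\Phi^1_{t_1}\circ\dots\circ\Phi^b_{t_b}(z).$$
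This is well defined whether or not the flows commute. For each $t$, it maps $N$ diffeomorphically onto the fibre over $t \bmod\mathbb Z^b$. So it trivializes the pullback of $P$ to $(\mathbb R/m\mathbb Z)^b$, and it is a finite covering. This proves assertion 1.

### The fundamental group

Integrating (7) shows that $\det J(t)\le C(1+t)^{C_0}$ along minimal geodesics from a point of $\widetilde M$. The distortion is bounded because $M$ is closed. By Lemma 2.2, balls in $\widetilde M$ have polynomial volume growth. Since $F$ is bi-Lipschitz to a Riemannian metric on $M$, Milnor's argument [M] shows that $\pi_1(M)$ has polynomial growth. By Gromov's theorem [G], it has a nilpotent subgroup of finite index, which we may take to be torsion-free.

Every finite cover of $M$ satisfies (3), so it has $b_1\le n$ by assertion 1. Among the finite covers with torsion-free nilpotent fundamental group, choose one with maximal first Betti number $\ell$. By assertion 1, it is finitely covered by $N\times T^\ell$, with $N$ closed and connected. Maximality gives $b_1(N)=0$.

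Thus $\pi_1(N)$ is a finitely generated nilpotent group with finite abelianization, so it is finite. It is also torsion-free, so it is trivial. This proves assertion 2.

### Rigidity

If $M$ is aspherical, then $N$ is a closed contractible manifold, hence a point. After passing to a finite cover, we may therefore assume $b=n$.

For each $x$, the map $a\mapsto\omega_a(x)$ has differential $\xi\mapsto\theta_\xi(x)$, which is an isomorphism. By homogeneity it induces a local diffeomorphism between $(n-1)$-spheres. Its image is open and closed, so it is onto. Hence every nonzero tangent vector is $V_a(x)$ for some $a$, and Proposition 4.2 gives $K\equiv0$.

By Akbar-Zadeh's theorem [AZ], a closed Finsler manifold with $K\equiv0$ is locally Minkowskian. ∎

## 6. Proof of Proposition D

On $\mathbb R\times\mathbb R^{n-1}$, with coordinates $(a,w)$, let
$$q_0=a^2+|w|^2,\qquad q_1=\tfrac12a^2+\Lambda|w|^2,$$
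where $\Lambda$ is large. Choose a smooth even convex function $\chi$ with $\chi(t)=|t|$ for $|t|\ge1/10$. Form the regularized maximum
$$q=\frac{q_0+q_1}{2}\Big(1+\chi\Big(\frac{q_0-q_1}{q_0+q_1}\Big)\Big)\ge\max(q_0,q_1).$$
As a function of $(q_0,q_1)$, this is convex, $1$-homogeneous and nondecreasing in each variable. So $\sqrt q$ is a smooth, strongly convex, reversible norm. It is $O(1)\times O(n-1)$-invariant, and it is Euclidean on an open cone $\mathcal C$ around the $a$-axis. Its Busemann–Hausdorff density $\sigma_\Lambda$ tends to infinity with $\Lambda$.

Let $\beta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. At a point $(r,\theta)\in\mathbb R\times S^{n-1}$, define
$$F_\varepsilon^2=(1-\beta(\varepsilon r))\,q_0+\beta(\varepsilon r)\,q,$$
where $a=\dot r$ and $|w|$ is the round norm of $\dot\theta$. This metric is reversible and complete.

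For directions in $\mathcal C$, it coincides with the Riemannian product metric, so $\mathrm{Ric}\ge0$ there.

If $\beta(\varepsilon r)$ is replaced by a constant, the norm is parallel for the Levi-Civita connection of the product. The metric then has the same geodesic spray as the product, so its Ricci curvature is $(n-2)|w|^2$. On unit vectors outside $\mathcal C$, this has a positive lower bound independent of the constant. The derivatives of $\beta(\varepsilon r)$ tend uniformly to $0$ with $\varepsilon$. By compactness, $F_\varepsilon$ has $\mathrm{Ric}\ge0$ everywhere for small $\varepsilon$. Fix such an $\varepsilon$.

The distance between points at heights $r$ and $r'$ lies between $|r-r'|$ and $|r-r'|+C'$, for some constant $C'$. Take $p$ at height $-R$. Then $B(p,R)$ lies in $\{-2R<r<0\}$, while $B(p,2R)$ contains $\{1/\varepsilon<r<R-C'\}$. Therefore
$$\liminf_{R\to\infty}\frac{\mathrm{vol}\,B(p,2R)}{\mathrm{vol}\,B(p,R)}\ge\frac{\sigma_\Lambda}{2},$$
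which is arbitrarily large. ∎

Taking instead a periodic $\beta$ with range $[0,1]$ gives metrics with $\mathrm{Ric}\ge0$ on $S^1\times S^{n-1}$. Some of their tangent norms are Euclidean and others are not. So the metrics in Theorem C need not be Berwald, and need not be invariant along the torus factor.
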